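\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\bV}{\mathbf V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ww}{\mathsf w}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{A product formula for Gan--Gross--Prasad periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Ichino--Ikeda formula says that a Gan--Gross--Prasad period on unitary groups is, in absolute value, the square root of a central $L$-value. We prove that these square roots are multiplicative under sums of Arthur parameters, phases included. The result holds over every number field, for generic cusp forms on $U(m)$ paired with cusp forms on $U(n)$, where $n$ is even and $m\ge n-1$ is odd. It is an analogue in arbitrary rank of Kohnen's formula for the product of two Fourier coefficients of a form of half-integral weight. The proof is a see-saw identity between two kernels built from residual Eisenstein series.
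\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
La formule d'Ichino--Ikeda ne donne que le module d'une p\'eriode de Gan--Gross--Prasad. Nous d\'emontrons que les p\'eriodes elles-m\^emes sont multiplicatives par rapport aux sommes de param\`etres d'Arthur du groupe unitaire impair. La preuve repose sur une identit\'e de balan\c coire entre deux noyaux issus de s\'eries d'Eisenstein r\'esiduelles.
\end{abstract}

\section*{Introduction}

\subsection{The context}

Jacquet and Rallis \cite{JR} introduced their trace formulae to relate periods on unitary groups to central $L$-values. Zhang \cite{Zh} compared the formulae under local hypotheses, and Zydor \cite{Zy} constructed them for all test functions. This has led to the conjecture of Gan, Gross and Prasad \cite{GGP}, and its Ichino--Ikeda refinement, for Bessel periods of unitary groups \cite{BLZZ,BCZ,BC}. In a relative trace formula, however, a period appears only multiplied by its complex conjugate. The present article concerns the phases that are lost in this way.

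Let $E/F$ be a quadratic extension of number fields, $\A$ the ad\`eles of $F$, and $\psi$ a non-trivial character of $\A/F$. Fix a finite set $S$ of places of $F$ containing the archimedean places, the places above $2$, and those where $E$ or $\psi$ ramifies. A vector is \emph{spherical} if it is fixed by the standard maximal compact subgroups outside $S$. Fix a split hermitian space $W$ of even dimension $n\ge2$. For odd $m$ let $G_m$ be the quasi-split unitary group in $m$ variables. If $m\ge n-1$, cusp forms $\varphi$ on $G_m$ and $\xi$ on $U(W)$ have a Bessel period $\cP(\varphi,\xi)$. For $m=n\pm1$ it is the integral of $\varphi\xi$ over the smaller group.

By a \emph{parameter} we mean an isobaric sum $\Psi=\Pi_1\boxplus\dots\boxplus\Pi_k$ of distinct unitary cuspidal representations of groups $\GL_{d_i}(\A_E)$, unramified outside $S$, such that each $L(s,\Pi_i,\mathrm{As}^+)$ has a pole at $s=1$. Its dimension is $\sum d_i$. Two parameters are \emph{disjoint} if they have no common summand. A parameter of odd dimension $m$ is the base change of a unique generic cuspidal representation $\pi(\Psi)$ of $G_m$. A spherical $\varphi\in\pi(\Psi)$ is determined by its Whittaker function $\ww_\varphi$ on $G_m(F_S)$.

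Let $\cS$ be the set of cuspidal representations $\sigma$ of $U(W)$ which have a generic Arthur parameter and non-zero spherical vectors. For each $\sigma$ we fix an isometry from its spherical vectors onto a model of $\sigma_S=\otimes_{v\in S}\sigma_v$. The space of Bessel functionals on $\pi(\Psi)_S\otimes\sigma_S$ has dimension at most one. If it is non-zero, we say that $\sigma$ \emph{matches} $\Psi$. We then choose a generator $\ell$, depending only on $(\Psi_S,\sigma_S)$, and define $p(\Psi,\sigma)\in\C$ by
\begin{equation}\label{eq:p}
\cP(\varphi,\xi)=p(\Psi,\sigma)\,\ell(\ww_\varphi\otimes\xi)
\qquad(\varphi\in\pi(\Psi),\ \xi\in\sigma\text{ spherical}).
\end{equation}
Otherwise we put $p(\Psi,\sigma)=0$. Suppose that $\sigma$ matches $\Psi$ and that both are tempered. The Ichino--Ikeda formula \cite[Theorem 1.3.6.1]{BC}, divided by its special case for Whittaker coefficients, gives
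\begin{equation}\label{eq:II}
|p(\Psi,\sigma)|^2=c(\Psi_S,\sigma_S)\,
\frac{L^S(\frac12,\Psi\times\sigma)}{2^{k(\sigma)}L^S(1,\sigma,\mathrm{Ad})}.
\end{equation}
Here $c(\Psi_S,\sigma_S)>0$, and $k(\sigma)$ is the number of summands in the Arthur parameter of $\sigma$.

The numerator in \eqref{eq:II} is multiplicative in $\Psi$. Is the square root $p(\Psi,\sigma)$ multiplicative too? Square roots of central values, and the problem of their signs, are discussed in \cite{AV,BZSV}. There are classical answers in small rank. Kohnen \cite{Ko} expresses the product $c(|D_1|)\overline{c(|D_2|)}$ of two Fourier coefficients of half-integral weight as the period against a genus character, whose parameter is $\chi_{D_1}\boxplus\chi_{D_2}$. Bessel periods of Yoshida lifts are products of two toric periods \cite{PT}. Related see-saw identities hold for theta lifts \cite{GI1} and for Miyawaki lifts \cite{Ik,At}. In these examples the summand that is split off has dimension one or two.

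\subsection{Our results}

Our first theorem splits off a summand of any even dimension. Neither theorem assumes temperedness.

\begin{theo}[cf.\ \S\ref{par:proof1}]\label{thm:1}
Let $\Pi$ be a parameter of even dimension. There are complex numbers $t(\Pi;\sigma,\sigma^\flat)$, indexed by the pairs $\sigma,\sigma^\flat\in\cS$ with the same Arthur parameter, which have the following property. Let $\Psi$ be a parameter of any odd dimension $m\ge n-1$, disjoint from $\Pi$. If $\sigma$ matches $\Pi\boxplus\Psi$ and $\sigma^\flat$ matches $\Psi$, then
\[
p(\Pi\boxplus\Psi,\sigma)=\lambda\cdot t(\Pi;\sigma,\sigma^\flat)\cdot p(\Psi,\sigma^\flat),
\]
where $\lambda\in\C^\times$ depends only on $\Pi$ and on the local components $\Psi_S,\sigma_S,\sigma_S^\flat$. If no $\sigma^\flat$ with the parameter of $\sigma$ matches $\Psi$, then $p(\Pi\boxplus\Psi,\sigma)=0$.
\end{theo}

For tempered data with $p(\Psi,\sigma^\flat)\ne0$, \eqref{eq:II} shows that $|\lambda t|^2$ equals $L^S(\frac12,\Pi\times\sigma)$ times a local constant. Thus one square root of this central value serves for all $\Psi$, in all ranks. The next statement does not involve $\lambda$.

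\begin{cor}\label{cor:1}
\begin{enumerate}
\item Let $k$ be odd. For $1\le i\le k$ let $\mathcal A_i$ be a set of parameters of odd dimension at least $n-1$, all with the same components at $S$. Suppose that members of different sets are disjoint. If the left side below is not identically zero, there are $\sigma_i\in\cS$ with the parameter of $\sigma$, and a constant $c\ne0$, such that
\[
p(\Psi_1\boxplus\dots\boxplus\Psi_k,\sigma)=c\prod_{i=1}^kp(\Psi_i,\sigma_i)
\qquad(\Psi_i\in\mathcal A_i).
\]
\item Let $\sigma,\sigma'\in\cS$ have the same components at $S$, and put $\rho(\Psi)=p(\Psi,\sigma')/p(\Psi,\sigma)$. For each $\Pi$ of even dimension there is a number $u(\Pi)$ such that $\rho(\Pi\boxplus\Psi)=u(\Pi)\rho(\Psi)$ for all $\Psi$ for which both sides are defined.
\end{enumerate}
\end{cor}

Under a local hypothesis we obtain a complete factorization, with no condition on the sizes of the summands. It applies in particular to the corank one periods studied in \cite{JR,Zy,BCZ}.

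\begin{theo}[cf.\ \S\ref{par:proof2}]\label{thm:2}
Suppose that $S$ contains a finite place which splits in $E$. Let $\sigma\in\cS$ be such that, at each non-split $v\in S$, the $L$-parameter of $\sigma_v$ has trivial component group. Then one can attach to every cuspidal parameter $\Pi$ a number $s(\Pi,\sigma)$, which vanishes exactly when $L(\frac12,\Pi\times\sigma)$ does, such that
\[
p(\Pi_1\boxplus\dots\boxplus\Pi_k,\sigma)=\lambda\prod_{i=1}^k s(\Pi_i,\sigma)
\]
whenever the $\Pi_i$ are distinct and their total dimension is odd and at least $n-1$. The constant $\lambda\in\C^\times$ depends only on $\sigma$ and on the components of the $\Pi_i$ at $S$.
\end{theo}

Let us describe the proof. From residues of Eisenstein series attached to $\Pi$ we form two kernels. The first lifts cusp forms from $G_m$ to $G_{m+d}$, where $d=\dim\Pi$, and adds $\Pi$ to their parameter. The second acts on cusp forms on $U(W)$ and preserves their parameter. It does not depend on $m$, and it defines $t$. Theorem \ref{thm:seesaw} shows that Bessel periods intertwine the two kernels. This gives Theorem \ref{thm:1}. Theorem \ref{thm:2} follows by adding auxiliary summands and then cancelling them. The cancellation uses the Gan--Gross--Prasad conjecture, and hence the trace formulae of \cite{Zy}.

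Kernels of this type are due to Ginzburg \cite{Gi}, who used them to construct endoscopic lifts of generic forms; see also \cite{Ji,GS}. We use the exchange of roots from \cite{GRS} and the idea of deforming a grading from \cite{GGS}. We prove the properties of the kernels that we need. The new results are the product formulae and the see-saw identity behind them.

We do not compute $\lambda$. Nor do we treat $m<n-1$, or decompositions of the parameter of $\sigma$.

\section{Prolegomena}

\subsection{Notation}

All hermitian spaces below are orthogonal sums of hyperbolic planes and lines $\la\pm1\ra$. They carry self-dual lattices over the $S$-integers, which define the maximal compact subgroups outside $S$. The vectors and decompositions that we fix are $S$-integral. We write $[H]=H(F)\backslash H(\A)$. Representations are spaces of smooth vectors, of moderate growth at infinity, and linear forms are continuous. If $X$ is an automorphic representation, $X_S$ is its space of spherical vectors. Measures on unipotent quotients have mass one. Other measures are normalized so that our identities contain no constants.

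\subsection{Fourier coefficients and periods}\label{par:bessel}

Let $\bV$ be a hermitian space, $D\subset U(\bV)$ a unipotent $F$-subgroup with Lie algebra $\mathfrak d$, and $y\in\mathfrak u(\bV)$ an element with $\tr(y[\mathfrak d,\mathfrak d])=0$. Put $\psi_y(\exp Z)=\psi(\tr yZ)$. The \emph{coefficient} along $(D,y)$ is the linear form
\[
\Phi\mapsto\int_{[D]}\Phi(u)\psi_y(u)^{-1}\,du .
\]
A \emph{grading} $h$ is a decomposition $\bV=\bigoplus\bV_i$ with $\la\bV_i,\bV_j\ra=0$ for $i+j\neq0$. We call $i$ the weight of $\bV_i$. If the weights are integers and $x\in\mathfrak u(\bV)$ has degree $-1$, we write $\cF_{h,x}$ for the coefficient along $(U_{>0},x)$. Here $U_{>0}$ corresponds to the elements of positive degree.

Let $M=M_0\perp(Ee\oplus Ee^*)$, with $e,e^*$ isotropic and $\la e,e^*\ra=1$. The stabilizer of $e$ is $U(M_0)\ltimes N_e$. The group $N_e$ is a Heisenberg group with centre $Z_e$, and $N_e/Z_e\simeq M_0$. For $u\in M_0$ put
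\[
z_{e,u}(a)=\la a,e^*\ra u-\la a,u\ra e^*.
\]
This element sends $e$ to $u$. It defines the character $a\mapsto\psi(\mathrm{Tr}_{E/F}\la a,u\ra)$ of $N_e/Z_e$. We call $u$ the \emph{label} of this character.

A \emph{chain} in $M$ is a sequence $f_1,\dots,f_{l+1}$ together with a decomposition
\[
M=H_1\perp\dots\perp H_l\perp Ef_{l+1}\perp M^\sharp,
\]
where $f_i$ is an isotropic vector of the hyperbolic plane $H_i$ for $i\le l$. Its \emph{Bessel coefficient} is obtained by taking, for $i=1,\dots,l$ in turn, the coefficient along $N_{f_i}\subset U(H_i\perp\dots\perp M^\sharp)$ with label $f_{i+1}$. The result is a function on $[U(M^\sharp)]$.

Let $V_m$ be the sum of $\la1\ra$ and $(m-1)/2$ hyperbolic planes, so that $G_m=U(V_m)$. If $m>n$, fix a chain in $V_m$ with last vector of norm $1$ and with $M^\sharp=W$. Then $\cP(\varphi,\xi)$ is the integral over $[U(W)]$ of $\xi$ times the Bessel coefficient of $\varphi$. We write $R=U(W)\ltimes N_R$ for the corresponding subgroup of $G_m$. For $n=0$ this definition gives the Whittaker coefficient. If $m=n-1$, then $W=V_m\perp\la-1\ra$; we put $R=G_m$ and $\cP(\varphi,\xi)=\int_{[G_m]}\varphi\xi$.

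\subsection{The results that we quote}

We use the basic theory of Eisenstein series \cite{MW} and the following results.
\begin{itemize}
\item[(A)] Mok's classification for quasi-split unitary groups \cite{Mok}, including multiplicity one for generic parameters. Our theorems inherit its dependence on the twisted weighted fundamental lemma. For odd $m$, a generic local packet of $G_m$ has exactly one generic member \cite{At2}, and $\pi(\Psi)$ is globally generic \cite{GRS}. An isobaric representation over $E$ is determined by its components at almost all places split over $F$ \cite[Theorem A]{Ra}.
\item[(B)] The local Gan--Gross--Prasad conjecture \cite[Conjectures 17.1 and 17.3]{GGP}, proved in \cite{BP}, \cite[Proposition 9.3]{GI2} and \cite{Xu}. In a generic Vogan packet exactly one relevant pair has a Bessel functional. The functional is unique up to a scalar, and the pair is given by the root number character. In particular, at most one member of $\cS$ with a given parameter matches a given $\Psi$.
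\item[(C)] The global conjecture \cite[Theorem 1.3.3.1]{BC}. One has $L(\frac12,\Psi\times\sigma)\ne0$ if and only if some cuspidal pair with these parameters, on relevant pure inner forms, has a non-zero Bessel period.
\item[(D)] For $v\notin S$, a non-zero Bessel functional on a pair of irreducible generic unramified representations does not vanish on the spherical vector. This is the uniqueness of Whittaker--Shintani functions; see \cite{Kh} for inert $v$, following \cite{KMS}, and \cite{Sa} for split $v$.
\end{itemize}
Statements (C) and (D) are used only for Theorem \ref{thm:2}.

\subsection{Exchange of roots}

Let $D,D'$ be unipotent $F$-subgroups such that $DD'$ is a group whose commutator subgroup lies in $C=D\cap D'$. Let $\chi,\chi'$ be characters of $[D],[D']$ which agree on $[C]$. Suppose that $\chi([\cdot,\cdot])$ puts $D/C$ and $D'/C$ in perfect duality. For a $(D'(\A),\chi')$-equivariant linear form $\mu$ on an automorphic representation $X$, put
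\[
\cE\mu(\Phi)=\int_{C(\A)\backslash D(\A)}\mu(y\Phi)\chi(y)^{-1}\,dy .
\]

\begin{lem}[cf.\ {\cite[Lemma 7.1]{GRS}}]\label{lem:ex}
\begin{enumerate}
\item The map $\cE$ is a bijection onto the $(D(\A),\chi)$-equivariant forms. It sends the coefficient along $(D',\chi')$ to the coefficient along $(D,\chi)$.
\item It commutes with any $F$-group without rational characters which normalizes the data.
\item For each $\Phi$ there is a vector $\Phi^\flat$ such that $\cE\mu(\Phi)=\mu(\Phi^\flat)$ for all $\mu$.
\item The integral over $F_S$ defines a bijection with properties 2 and 3 for forms on $X_S$. If the duality is perfect over the $S$-integers, it agrees with $\cE$ on spherical vectors.
\end{enumerate}
\end{lem}

\begin{proof}
By Dixmier--Malliavin we may assume that $\Phi=\alpha*\Phi_1$ with $\alpha\in C_c^\infty(D'(\A))$. Then $\mu(y\Phi)=\hat\alpha(y)\mu(y\Phi_1)$, where $\hat\alpha$ is a Schwartz--Bruhat function on $(C\backslash D)(\A)$. This proves convergence. It also proves 3, with $\Phi^\flat=\int\hat\alpha(y)\chi(y)^{-1}y\Phi_1\,dy$ along a polynomial section. By Fourier inversion, the integral with $D$ and $D'$ interchanged is inverse to $\cE$.

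The coefficient along $C$ is the sum over $(C\backslash D)(F)$ of the translates of the coefficient along $D'$. Integrating over $D(F)C(\A)\backslash D(\A)$ gives the rest of 1. Assertion 2 is a change of variables. The same arguments apply over $F_S$. Finally, for spherical $\Phi$ the integrand vanishes unless $y$ is integral outside $S$.
\end{proof}

A composite of such maps will be called an \emph{exchange}. It is injective and has property 3.

\subsection{A criterion for cuspidality}

\begin{lem}\label{lem:cusp}
Let $f$ be a spherical function of uniform moderate growth on the automorphic quotient of a quasi-split unitary group. Let $\Xi$ be a discrete generic Arthur parameter. Suppose that, at every split $v\notin S$, the function $f$ is a generalized Hecke eigenvector with the eigenvalues of $\Xi$. Then $f$ is a finite sum of cusp forms with parameter $\Xi$.
\end{lem}

\begin{proof}
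Suppose that $f$ is not cuspidal. Take a parabolic subgroup $P$, with Levi factor $M$, which is minimal subject to $f_P\ne0$. Pair a translate of $f_P$ over $M(F)\backslash M(\A)^1$ with a suitable spherical vector in an irreducible cuspidal representation. This gives a non-zero smooth function $f_0$ on $\fa_M$.

The spherical Hecke algebra of $M(F_v)$ acts on such functions by finite combinations of translations. These include the translations by a lattice proportional to $\log q_v$. This algebra is finite over the Hecke algebra of the whole group. Take two split places of different residue characteristics. Then the translates of $f_0$ by a dense subgroup of $\fa_M$ span a finite-dimensional space. This space contains all translates of $f_0$, and hence contains an exponential.

So a representation induced from a cuspidal representation of $M$ has the Satake parameters of $\Xi$ at all split $v\notin S$. By (A), $\Xi$ contains $\rho\boxplus\rho^*$ for some cuspidal $\rho$, where $\rho^*$ is the conjugate dual. This is impossible, since the summands of $\Xi$ are distinct and conjugate self-dual. Thus $f$ is cuspidal, and (A) finishes the proof.
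\end{proof}

\section{Residual representations}

From now on $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ is a parameter of even dimension $d=2r+2$. At a split place $v\notin S$ we choose a place of $E$ above $v$, and write the component of $\Pi$ there as $\chi_1\times\dots\times\chi_d$.

\subsection{The representations $X_b$}

Let $b=2q$ and let $\bV$ be split of dimension $db$. Let $\mathrm E(f,s)$ be the Eisenstein series on $U(\bV)$ induced from $\bigotimes_{j=1}^q\bigotimes_{i=1}^k\Pi_i|\det|^{s_{ij}}$. Put $s^\circ_{ij}=q+\frac12-j$. Let $\Delta(s)$ be the product of the $kq$ affine forms
\begin{equation}\label{eq:sing}
s_{ij}-s_{i,j+1}-1\quad(j<q),\qquad 2s_{iq}-1 .
\end{equation}
We call the corresponding roots \emph{singular}.

Let $B\subset\bV$ be isotropic of dimension $d$, with a basis. For an automorphic form $\Phi$, take its constant term along the stabilizer of $B$, and then its Whittaker coefficient on $\GL(B)$. We denote the resulting function on $[U(B^\perp/B)]$ by $\mathbf c(\Phi)$.

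\begin{prop}\label{prop:X}
The functions $\Delta(s)\mathrm E(f,s)$ are holomorphic at $s^\circ$. Their values form an irreducible representation $X_b$, with $X_0=\C$. Moreover:
\begin{enumerate}
\item For split $v\notin S$, the component $X_{b,v}$ is induced from the character $\bigotimes_s\chi_s\circ\det$ of $\GL_b(F_v)^d$.
\item For $b\ge2$ we have $\mathbf c(X_b)\subset X_{b-2}$, and $\mathbf c(X_{b,S})$ is dense in $X_{b-2,S}$.
\end{enumerate}
\end{prop}

\begin{proof}
Factor the intertwining operators $M(w,s)$ into operators of rank one. At $s^\circ$ their arguments are non-negative integers. Argument $0$ lies on the unitary axis, where the operator is holomorphic and invertible. At arguments $\ge1$ the local integrals converge, because the exponents of the local components of $\Pi$ have absolute value less than $\frac12$. The unramified places contribute quotients of partial Rankin--Selberg and Asai $L$-functions. By Jacquet--Shalika and Shahidi these do not vanish, and their only poles are simple poles along the hyperplanes \eqref{eq:sing}. This proves holomorphy.

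Only those $w$ which invert all singular roots contribute to the cuspidal constant terms of the value. They make every exponent negative, so the value is square-integrable. Different $w$ give different cuspidal data, and the longest $w$ contributes non-trivially on spherical vectors. Hence $X_b$ is a non-zero semisimple quotient of a product of standard modules. It is therefore the product of their Langlands quotients. This gives 1, because the segments of the characters $\chi_s\circ\det$ are not linked.

For 2, write the constant term as a sum over $w$ of Eisenstein series on $\GL(B)\times U(B^\perp/B)$, applied to $M(w,s)f$. Their parameters are dominant. The Whittaker coefficient of the factor on $\GL(B)$ is thus holomorphic at $s^\circ$. So a term survives multiplication by $\Delta$ only if each singular root is either inverted by $w$ or sent into the unitary factor.

Apply this condition to the roots \eqref{eq:sing} for fixed $i$, starting from $j=q$. It shows that only the block $(i,1)$ can be sent to $\GL(B)$, and only with a change of sign. Since $\dim B=d$, this must happen for every $i$. One term remains, and its unitary factor is the residue defining $X_{b-2}$. This term is non-zero on spherical vectors, because the longest operator factors through $M(w,s)$ and $\Pi$ is generic. Density follows from irreducibility.
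\end{proof}

\begin{lem}\label{lem:van}
Let $(D,y_0)$ be as in \S\ref{par:bessel}, and let $v\notin S$ be split. Suppose that $y^d\ne0$ for all $y\in y_0+\mathfrak d^\perp(F_v)$. Then the coefficient along $(D,y_0)$ vanishes on $X_b$.
\end{lem}

\begin{proof}
Otherwise $X_{b,v}$ has a non-zero $(D(F_v),\psi_{y_0})$-equivariant form. By Proposition \ref{prop:X} and \cite[\S6]{BZ}, the character $\psi_{y_0}$ is then trivial on $D\cap P$ for some parabolic subgroup $P$ of type $(b,\dots,b)$. So $y_0+\mathfrak d^\perp$ meets the nilradical of $\operatorname{Lie}P$, whose elements satisfy $y^d=0$.
\end{proof}

\subsection{Moving a Jordan block}\label{par:wall}

Let $(h,x)$ be as in \S\ref{par:bessel}. Suppose given a graded $x$-stable decomposition
\[
\bV=\bV^\circ\perp(B\oplus B^*)
\]
with $B,B^*$ isotropic, and suppose that
\begin{equation}\label{eq:hyp}
\text{every $E[x]$-linear map $B\to\bV^\circ\oplus B^*$ of positive degree is zero.}
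\end{equation}
For $t\ge0$ let $h_t$ be the grading obtained by adding $t$ to the weights of $B$ and $-t$ to those of $B^*$. Then $x$ still has degree $-1$. Let $U_t$ be the unipotent group corresponding to the elements of $h_t$-degree $>\frac12$. Thus $U_0=U_{>0}$.

The group $U_t$ changes at finitely many values $t>0$, which we call \emph{walls}. At a wall the part of degree $\frac12$ is $\fa^+\oplus\fa^-$, where the degree increases with $t$ on $\fa^+$ and decreases on $\fa^-$. We write $U_t\fa$ for $U_t\exp\fa$. Then $U_{t\pm\varepsilon}=U_t\fa^\pm$ for small $\varepsilon>0$.

Let $\mathfrak b$ be the subspace of degree $-\frac12$ dual to $\fa^+$. If $t\in\frac12+\mathbb Z$, the spaces $\fa^-$ and $\mathfrak b$ consist of maps $B\to\bV^\circ$ together with their adjoints. If $t\in\frac14+\frac12\mathbb Z$, they consist of maps $B\to B^*$. Let $\fa_0$ be the centralizer of $x$ in $\fa^+$. Its dual is $\mathfrak b/[x,\fa^-]$.

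\begin{lem}\label{lem:wall}
For $z\in\mathfrak b$, the coefficient along $(U_t\fa^-\fa_0,\,x+z)$ is obtained by an exchange from the coefficient along $(U_t\fa^+,\,x+z)$.
\end{lem}

\begin{proof}
Elements of $\fa^-$ have positive $h$-degree. By \eqref{eq:hyp}, $\operatorname{ad}x$ is injective on $\fa^-$. So the form $\tr(x[\cdot,\cdot])$ puts $\fa^-$ and $\fa^+/\fa_0$ in perfect duality. It vanishes on $\fa^+$ and on $\fa^-\oplus\fa_0$. Also $z$ is orthogonal to $\operatorname{Lie}U_t$, which contains all the commutators. Apply Lemma \ref{lem:ex} with $C=U_t\fa_0$.
\end{proof}

These groups are defined by filtrations of the lattice, and their characters are linear in $u-1$. Our verifications of \eqref{eq:hyp} will hold over every residue field outside $S$. So part 4 of Lemma \ref{lem:ex} applies to $S$-integral data.

\subsection{The coefficients $\cF_{Y,M}$}

Let $Y$ be a subspace, possibly degenerate, of a hermitian space $M$. Let $\bV(Y,M)$ be the graded hermitian space with $M$ in weight $0$, a copy of $Y$ in each weight $1,\dots,r$, and the dual spaces in the opposite weights. Let $x$ be the skew-adjoint map of degree $-1$ given in positive weights by identity maps and the inclusion $Y\subset M$. We write $\cF_{Y,M}$ for $\cF_{h,x}$. The stabilizer of $Y$ in $U(M)$ acts diagonally on $\bV(Y,M)$, preserving $h$ and $x$. If $r=0$, then $\bV(Y,M)=M$ and $\cF_{Y,M}$ is evaluation at $1$.

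Let $V_0,V_0'$ be hermitian spaces and let $0\le a\le r$. Consider
\[
\bV=\bV(V_0,V_0\perp V_0')\perp(B\oplus B^*).
\]
Here $B$ has a basis $e_a,\dots,e_0=e$, with $e_i$ of weight $i$, $xe_i=e_{i-1}$ and $xe=0$. Put $M_0=V_0'$ if $a<r$, and $M_0=V_0\perp V_0'$ if $a=r$. Let $N_e$ be the Heisenberg group attached to $M_0$. For $a=r$ we have
\begin{equation}\label{eq:state}
\bV=\bV(Y,M),\qquad Y=V_0\oplus Ee,\qquad M=M_0\perp(Ee\oplus Ee^*),
\end{equation}
and $N_e$ acts diagonally. For $u\in M_0$, let $\cF_u$ be $\cF_{h,x}$ followed by the coefficient along $N_e$ with label $u$.

\begin{lem}\label{lem:raise}
The form $\cF_u$ is obtained by an exchange from $\cF_{h_1,\,x+z_{e,u}}$. The exchange commutes with the stabilizer of $u$ in $U(V_0)\times U(V_0')$.
\end{lem}

\begin{proof}
Since $x$ is injective in positive weights and $x^{a+1}e_a=0$, condition \eqref{eq:hyp} holds. The only walls in $[0,1]$ are $\frac14$ and $\frac12$. At $\frac14$ we have $\fa^-=0$, and the group $Z_e$ is added. At $\frac12$, the space $\fa_0$ consists of the $E[x]$-linear maps $\bV^\circ\to B$ of degree $0$. The module $\bV^\circ$ is generated by $V_0'$ in weight $0$ and by $V_0$ in weight $r$. Hence $\fa_0=\operatorname{Lie}(N_e/Z_e)$. Apply Lemma \ref{lem:wall} with $z=z_{e,u}$.
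\end{proof}

The following proposition is the inductive step in the see-saw identity.

\begin{prop}\label{prop:remove}
Assume \eqref{eq:state}, with $\bV$ split of dimension $db$. Let $u=w+w'$, with $w\in V_0$ and $0\ne w'\in V_0'$. The following hold on $X_b$.
\begin{enumerate}
\item If $\la u,u\ra\ne0$, then $\cF_u=0$.
\item Suppose that $w=0$, and that $w'$ is isotropic and is the first vector of a chain in $V_0'$. Then $\cF_u$ followed by the Bessel coefficient of this chain is zero.
\item Suppose that $\la u,u\ra=0$ and $w\ne0$. Put $M_1=(u^\perp\cap M_0)/Eu$, and let $Y_1\subset M_1$ be the image of $w^\perp\cap V_0$. Then
\[
\cF_u=\cE(\cF_{Y_1,M_1}\circ\mathbf c)
\]
for an exchange $\cE$ which commutes with the stabilizer of $u$ in $U(V_0)\times U(V_0')$. This stabilizer acts on $X_{b-2}$ through its image in $U(M_1)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:raise} we may replace $\cF_u$ by $\cF_{h_1,x+z_{e,u}}$. We rename this pair $(h,x)$. Now $e_r$ spans the highest weight $r+1$, the weight zero part is $M_0$, and $x^{r+1}e_r=u$.

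1. We have $\la x^de_r,e_r\ra=\pm\la u,u\ra$. If $y-x$ has only components of degree $\ge0$, then $x^d$ is the component of degree $-d$ of $y^d$. So Lemma \ref{lem:van} applies.

2. Let $x'\in\mathfrak u(V_0')$ define the Bessel coefficient, and let $\mathfrak p'$ be the parabolic subalgebra of the chain. We consider elements $y=x+y_0+y_1+\cdots$, with $y_i$ of degree $i$, such that the $V_0'\to V_0'$ block of $y_0$ lies in $x'+\mathfrak p'$. We must show that $y^d\ne0$.

Let $a_s$ be the weight zero component of $y^se_r$, and put $L=V_0'\cap w'^\perp$. Then $a_{r+1}=w'\in L$ and $xL=0$. Suppose that $a_{r+1},\dots,a_s$ lie in $L$. Then $y^{s+1}e_r$ has no component of negative weight. Moreover $a_{s+1}\equiv y_0a_s$ modulo $V_0\oplus Ew'$. So, for the grading defined by the chain, the lowest component of the $V_0'$-part of $a_{s+1}$ is $x'^{\,s-r}w'$.

Some power of $x'$ sends $w'$ out of $L$. Hence there is a first $s\ge r+2$ with $a_s\notin L$. For this $s$ we have $x^ra_s\ne0$, and this vector is the component of weight $-r$ of $y^{s+r}e_r$. Since $s+r\ge d$, we get $y^d\ne0$.

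3. Now $x^d=0$. Let $B$ denote $E[x]e_r$. It is isotropic, and it has dimension $d$ because $w\neq0$. Choose $w^*\in V_0$ with $\la w^*,w\ra=1$. The vector $u^*=w^*-\frac12\la w^*,w^*\ra u$ is isotropic, and $\la u^*,u\ra=1$. It equals $x^rg$ for a vector $g$ of weight $r$. Then $B^*=E[x]g$ is isotropic and dual to $B$.

Let $\bV^\circ\simeq B^\perp/B$ be the orthogonal complement of $B\oplus B^*$. It has $M_1$ in weight $0$, and $w^\perp\cap V_0$ in each weight $1,\dots,r$. The latter space injects into $M_1$ since $w'\ne0$. Thus $\bV^\circ=\bV(Y_1,M_1)$. Condition \eqref{eq:hyp} holds because $e_r$ has the highest weight.

We move $B$ from $t=0$ to $t=\infty$. At a wall, expand the coefficient along $(U_t\fa^-,x)$ in a Fourier series on $\fa_0$. The terms are indexed by $z\in\mathfrak b/[x,\fa^-]$. We claim that only $z=0$ contributes.

By Lemmas \ref{lem:wall} and \ref{lem:van}, the term of $z$ vanishes unless $(x+z+y')^d=0$ for some $y'$ orthogonal to $\operatorname{Lie}U_{t+\varepsilon}$. For the grading $h_{t+\varepsilon}$, the element $z$ is homogeneous of degree between $-1$ and $-\frac12$, while $y'$ has degrees $>-\frac12$. Since $x^d=0$, the terms of lowest degree give
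\[
\sum_{i=0}^{d-1}x^izx^{d-1-i}=0 .
\]
Let $\bV'$ be $\bV^\circ$ or $B^*$, according to the wall. The operator $x+z|_B$ makes $B\oplus\bV'$ an extension of $B$ by $\bV'$. By the last equation, this is an extension of modules over $E[x]/(x^d)$. It splits because $B$ is free over this ring. So $z|_B=[x,a]$ for some $a:B\to\bV'$. Taking homogeneous and skew-adjoint parts gives $z\in[x,\fa^-]$. This proves the claim.

Thus $\cF_{h,x}$ is obtained by an exchange from the coefficient along $(U_t,x)$ for large $t$. That coefficient is $\cF_{Y_1,M_1}\circ\mathbf c$. Finally, the stabilizer of $u$ preserves $h$ and $x$ and fixes $B$ pointwise. It therefore preserves $B^\perp$, and the filtration defined by $h_t$ for each $t\ge0$. So it normalizes the data of every exchange.
\end{proof}

\section{The see-saw identity}

\subsection{The two kernels}

Let $\omega$ be the character of $[U(1)]$ such that $a\mapsto\omega(a/\bar a)$ is the central character of $\Pi$. Let $V,V'$ be hermitian spaces such that $\bV(V,V\perp V')$ is split of dimension $db$. The group $U(V)\times U(V')$ acts on $X_b$. We always twist the action of the first factor by $\omega(\det)^{-1}$. Put
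\[
\Theta_\Phi(g,g')=\cF_{V,V\perp V'}(gg'\Phi),\qquad g\in[U(V)],\ g'\in[U(V')].
\]
This function has uniform moderate growth. We need two cases. A minus sign means that the hermitian form is negated.
\begin{itemize}
\item $V=V_m$, $V'=-V_{m+d}$ and $b=m+1$. For a cusp form $\varphi$ on $G_m$ put
\[
\theta(\Phi,\varphi)(g')=\int_{[G_m]}\Theta_\Phi(g,g')\varphi(g)\,dg .
\]
\item $V=W$, $V'=-W$ and $b=n$. For a cusp form $\xi$ on $U(W)$ put
\[
T(\Phi,\xi)(g)=\int_{[U(W)]}\Theta_\Phi(g,g')\xi(g')\,dg' .
\]
\end{itemize}
In the second case we allow $n=0$. Then $T(\cdot,1)$ is the identity of $X_0=\C$.

\begin{prop}\label{prop:lift}
Let all vectors be spherical. If $\varphi\in\pi(\Psi)$ and $\Psi$ is disjoint from $\Pi$, then $\theta(\Phi,\varphi)$ is a finite sum of cusp forms with parameter $\Pi\boxplus\Psi$. If $\xi\in\sigma\in\cS$, then $T(\Phi,\xi)$ is a finite sum of cusp forms with the parameter of $\sigma$.
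\end{prop}

\begin{proof}
Lemma \ref{lem:app} in the appendix shows that these functions satisfy the hypothesis of Lemma \ref{lem:cusp}.
\end{proof}

\subsection{Unfolding}

\begin{theo}\label{thm:seesaw}
Let $n\ge0$ be even and let $m\ge n-1$ be odd. There are maps $\Phi\mapsto\Phi^\flat$ of $X_{m+1,S}$ to itself and $\kappa:X_{m+1,S}\to X_{n,S}$, depending only on $\Pi,m,n$, such that
\begin{equation}\label{eq:seesaw}
\cP\big(\theta(\Phi,\varphi),\xi\big)=
\int_{R(F_S)\backslash G_m(F_S)}\cP\big(g\varphi,\,T(\kappa(g\Phi^\flat),\xi)\big)\,dg
\end{equation}
for all spherical cusp forms $\varphi$ and $\xi$. The integral converges absolutely, and still does so if $\Phi^\flat$ is replaced by any spherical vector.
\end{theo}

\begin{proof}
Put $G=G_m$ and $j=(m+1-n)/2$. The chain in $V'=-V_{m+d}$ is $f_1,\dots,f_{r+j+1}$, and its last vector has norm $-1$.

\emph{Step 1.} Apply Lemma \ref{lem:raise} for $a=0,\dots,r-1$, with $e=f_{a+1}$ and $u=f_{a+2}$. This shows that $\cF_{V,V\perp V'}$, followed by the first $r$ steps of the Bessel coefficient, equals $\cE_0\cF_{Y_0,M^0}$. Here $\cE_0$ is an exchange, $Y_0=V_m\oplus Ef_{r+1}$, and $M^0$ is $V\perp V'$ with the first $r$ hyperbolic planes of the chain removed.

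Let $\mu_0$ be $\cF_{Y_0,M^0}$ followed by the remaining $j$ steps. The exchange $\cE_0$ commutes with these steps and with $G\times U(-W)$. Let $\Phi^\flat$ be the vector given by Lemma \ref{lem:ex} for $\cE_0$. Applying that lemma to the forms $\mu_0(gg'\,\cdot)$, we obtain
\begin{equation}\label{eq:step1}
\cP(\theta(\Phi,\varphi),\xi)=\int_{[G]}\int_{[U(-W)]}\mu_0(gg'\Phi^\flat)\varphi(g)\xi(g')\,dg'\,dg .
\end{equation}
If $j=0$, then $Y_0=W$ and $M^0=W\perp-W$. So \eqref{eq:step1} is the assertion, with $\kappa$ the identity. Assume from now on that $j\ge1$.

\emph{Step 2.} Let $w_1,\dots,w_j$ be the chain in $V_m$, and put $w_i'=f_{r+1+i}$. Let $V^{(i)}$ be the orthogonal complement of the first $i$ hyperbolic planes in $V_m$. Let $Q_i$ be the stabilizer of $w_i$ in $U(V^{(i-1)})$. Thus $Q_j=U(W)$.

The pair $(Y_0,M^0)$ has the form \eqref{eq:state}, with $e=f_{r+1}$. The form $\mu_0$ already includes the integration over $N_e\cap U(V')$. Expand it along the rest of $N_e$. The labels are $w+w_1'$ with $w\in V_m$. By parts 1 and 2 of Proposition \ref{prop:remove}, a term vanishes unless $w\ne0$ and $\la w,w\ra=-\la w_1',w_1'\ra$. By Witt's theorem these vectors form the $G(F)$-orbit of $w_1$. If $K_1$ is the term of $w_1$, then
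\[
\mu_0(\Phi)=\sum_{\gamma\in Q_1(F)\backslash G(F)}K_1(\gamma\Phi),
\qquad K_1=\cE_1(\mu_1\circ\mathbf c).
\]
The second equality is part 3 of the proposition. In it, $\mu_1$ is $\cF_{Y_1,M_1}$ followed by the last $j-1$ steps of the Bessel coefficient, and $\cE_1$ commutes with $Q_1\times U(-W)$.

Suppose that $j>1$. Then $(Y_1,M_1)$ again has the form \eqref{eq:state}, with $V_0=V^{(1)}$ and with $e$ the common image of $w_1'$ and $-w_1$. The groups $N_{w_1}$ and $N_{w_1'}$ map onto the two parts of $N_e$ which belong to $V_0$ and to $V_0'$. Both centres map onto $Z_e$. So $K_1$ is invariant under $Z_{w_1}(\A)$. Its expansion along $N_{w_1}$ corresponds under $\cE_1$ to the expansion of $\mu_1$ along the rest of $N_e$. We may therefore repeat the argument.

Let $K_{i+1}$ be the coefficient of $K_i$ along $N_{w_i}$ with label $-w_{i+1}$, and put $K=K_j$. At the last stage $w_j$ and $w_j'$ are anisotropic, so $(Y_j,M_j)=(W,W\perp-W)$. We obtain
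\begin{equation}\label{eq:exp}
\mu_0(\Phi)=\sum_{\gamma\in R(F)\backslash G(F)}K(\gamma\Phi),
\qquad K=\mathcal K(\cF_{W,W\perp-W}).
\end{equation}
Here $\mathcal K$ is the composite of the $j$ operations $\nu\mapsto\cE_i(\nu\circ\mathbf c)$. It commutes with $U(W)\times U(-W)$. By Lemma \ref{lem:ex} there is a map $\kappa$ on spherical vectors such that $\mathcal K\nu=\nu\circ\kappa$ for every form $\nu$ with the same equivariance as $\cF_{W,W\perp-W}$.

\emph{Step 3.} The series \eqref{eq:exp} converges absolutely and has moderate growth, for the same reason as the Whittaker expansion on a general linear group. Indeed, write $g=n\,t\,g_0\,k$ in the Iwasawa decomposition, with $n\in N_R(\A)$, $tw_i=t_iw_i$ for $i<j$, and $g_0\in U(Ew_j\perp W)(\A)$. By equivariance and integration by parts, $K(g\Phi)$ is bounded by a fixed power of the height times a Schwartz--Bruhat function of
\begin{equation}\label{eq:gauge}
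t_1^{-1},\quad t_1/t_2,\quad\dots,\quad t_{j-2}/t_{j-1},\quad t_{j-1}g_0^{-1}w_j .
\end{equation}
For $j=1$ the list consists of $g_0^{-1}w_1$ alone. The sum of the absolute values is then dominated by an Eisenstein series in its range of convergence.

Insert \eqref{eq:exp} in \eqref{eq:step1} and unfold. The form $K$ transforms under $N_R(\A)$ by the inverse of the Bessel character. So we get an absolutely convergent integral over $R(\A)\backslash G(\A)$, whose integrand on $G(F_S)$ is that of \eqref{eq:seesaw}.

Finally let $v\notin S$. For spherical $\Phi$, the number $K(g\Phi)$ vanishes unless all the quantities \eqref{eq:gauge} are integral at $v$. Their product is $g_0^{-1}w_j$, which has norm $1$. Hence the $t_i$ are units at $v$, and $g_0^{-1}w_j$ is integral at $v$. By Witt's theorem for self-dual lattices, $g_v\in R(F_v)G(\mathcal O_v)$. So the integral reduces to the places in $S$.
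\end{proof}

\subsection{Injectivity}\label{par:inj}

Fix local components $\Psi_S,\sigma_S,\sigma_S^\flat$, and a Bessel functional $\ell^\flat\neq0$ on $\pi(\Psi)_S\otimes\sigma_S^\flat$. Let $\mathcal T$ be the space of separately continuous bilinear maps $\tau:X_{n,S}\times\sigma_S\to\sigma_S^\flat$ with the equivariance of $T$:
\[
\tau(ugg'\Phi,g'\xi)=\psi_x(u)\,g\,\tau(\Phi,\xi)
\qquad\big(u\in U_{>0}(F_S),\ (g,g')\in U(W)(F_S)^2\big).
\]
This space does not depend on $\Psi$ or on $m$. Call $\tau$ \emph{convergent} if
\[
I_\tau(\Phi,\ww,\xi)=\int_{R(F_S)\backslash G_m(F_S)}\ell^\flat\big(g\ww\otimes\tau(\kappa(g\Phi),\xi)\big)\,dg
\]
converges absolutely for all $\Phi,\ww,\xi$. In that case put $\Lambda_\tau(\Phi,\ww,\xi)=I_\tau(\Phi^\flat,\ww,\xi)$.

\begin{prop}\label{prop:inj}
The linear map $\tau\mapsto\Lambda_\tau$ is injective on convergent elements. This also holds for $n=0$, where $\mathcal T=\C$ and $\ell^\flat(\ww)=\ww(1)$.
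\end{prop}

\begin{proof}
All groups in this proof are taken over $F_S$. Suppose that $\Lambda_\tau=0$. By the closed graph theorem, $I_\tau$ is continuous in $\Phi$. It has the equivariance of $\cF_{Y_0,M^0}$, and $\Lambda_\tau=\cE_0I_\tau$. Hence $I_\tau=0$.

Fix $\xi$ and put $\beta(\Phi,\ww)=\ell^\flat(\ww\otimes\tau(\kappa(\Phi),\xi))$. We claim that $\beta=0$. This is clear if $j=0$, so let $j\ge1$. The function $f(g)=\beta(g\Phi,g\ww)$ is integrable on $R\backslash G$, and so are all its right derivatives. By Sobolev's inequality, its integrals along the fibres of $R\backslash G\to Q_1\backslash G$ converge and vary continuously.

Convolve $\Phi$ with a test function on the part of $N_{f_{r+1}}$ which belongs to $V_m$. This multiplies $f(g)$ by the value of a Fourier transform at $g^{-1}w_1$. Such Fourier transforms are dense in $C_0(V_m(F_S))$. Since $I_\tau=0$, the fibre integrals vanish. In particular $\int_{R\backslash Q_1}f=0$ for all $\Phi$ and $\ww$.

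If $j>1$, convolve $\ww$ with a test function on $N_{w_1}$. On $U(V^{(1)})$ this multiplies $f(g)$ by a Fourier transform at $g^{-1}w_2$. The same reasoning reduces the domain of integration to $Q_2$. After $j$ steps we reach $f(1)=0$, which proves the claim.

The map $\mathcal K$ is injective, because exchanges are injective and $\mathbf c$ has dense image. Hence $\ell^\flat(\ww\otimes\tau(\Phi,\xi))=0$ for all $\Phi\in X_{n,S}$ and all $\ww,\xi$. The values of $\tau$ span an invariant subspace of the irreducible representation $\sigma^\flat_S$. Since $\ell^\flat\ne0$, this subspace is not dense. So $\tau=0$.
\end{proof}

\section{The product formulae}

\subsection{Proof of Theorem \ref{thm:1} and of its corollary}\label{par:proof1}

Let $\sigma,\sigma^\flat\in\cS$ have the same parameter. Restrict $T$ to $X_{n,S}\times\sigma_S$ and project onto $\sigma^\flat$. This gives an element $\tau(\sigma,\sigma^\flat)$ of the space $\mathcal T$ attached to $(\sigma_S,\sigma_S^\flat)$. Choose once and for all a generator of every line in each such space. Define $t$ by
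\[
\tau(\sigma,\sigma^\flat)=t(\Pi;\sigma,\sigma^\flat)\,\tau_0,
\]
where $\tau_0$ is a chosen generator; put $t=0$ if the left side is zero. This definition does not involve $\Psi$.

Now fix $\Psi_S$, and let $\varphi\in\pi(\Psi)$ be spherical. We apply Theorem \ref{thm:seesaw} twice.

First take $n=0$, and replace $\Phi$ by its translates under $G_{m+d}(F_S)$. We see that the Whittaker function of $\theta(\Phi,\varphi)$ on $G_{m+d}(F_S)$ depends on $\varphi$ only through $\ww_\varphi$. Denote it by $\theta_S(\Phi,\ww_\varphi)$. By Proposition \ref{prop:lift} and (A), it is the Whittaker function of the component of $\theta(\Phi,\varphi)$ in $\pi(\Pi\boxplus\Psi)$. By Proposition \ref{prop:inj}, $\theta_S\ne0$. So its values span a dense subspace of the Whittaker model. If $\sigma$ matches $\Pi\boxplus\Psi$, with local functional $\ell$, it follows that
\[
\Lambda(\Phi,\ww,\xi)=\ell\big(\theta_S(\Phi,\ww)\otimes\xi\big)
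\]
is not identically zero. The form $\Lambda$ depends only on $\Pi$, $\Psi_S$ and $\sigma_S$.

Next take the given $n$ and a spherical $\xi\in\sigma$. Decompose $\theta$ and $T$ by Proposition \ref{prop:lift}. By (B), only the component of $\theta$ in $\pi(\Pi\boxplus\Psi)$ contributes to the left side of \eqref{eq:seesaw}. Likewise, only the component of $T$ in the member $\sigma^\flat$ which matches $\Psi$ contributes to the right side. If there is no such member, then $p(\Pi\boxplus\Psi,\sigma)\Lambda=0$. This is the last assertion of the theorem. Otherwise \eqref{eq:seesaw} reads
\begin{equation}\label{eq:main}
p(\Pi\boxplus\Psi,\sigma)\,\Lambda=p(\Psi,\sigma^\flat)\,t(\Pi;\sigma,\sigma^\flat)\,\Lambda_{\tau_0}.
\end{equation}
If $p(\Psi,\sigma^\flat)t=0$, the right side is to be read as zero, and the theorem holds with any $\lambda$. If not, $\tau_0$ is convergent. Then \eqref{eq:main} and Proposition \ref{prop:inj} give $\Lambda_{\tau_0}=\lambda\Lambda$ with $\lambda\ne0$.

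Suppose that a second triple with the same components at $S$ gives $\tau_0'$ and $\lambda'$ in this way. Then $\tau_0/\lambda$ and $\tau_0'/\lambda'$ have the same image $\Lambda$. By Proposition \ref{prop:inj} they are equal. So $\tau_0$ and $\tau_0'$ are chosen generators of the same line. Hence $\tau_0=\tau_0'$ and $\lambda=\lambda'$. This proves Theorem \ref{thm:1}.

For part 1 of Corollary \ref{cor:1}, fix $i$ and apply the theorem with $\Pi=\boxplus_{i'\ne i}\Psi_{i'}$. Since the left side is not identically zero, there is a $\sigma_i$ with the parameter of $\sigma$ which matches the members of $\mathcal A_i$. It is unique by (B). As a function of $\Psi_i$, the left side is a multiple of $p(\Psi_i,\sigma_i)$. This holds for every $i$, so the left side is a multiple of the product. Part 2 holds with $u(\Pi)=t(\Pi;\sigma',\sigma')/t(\Pi;\sigma,\sigma)$. \qed

\subsection{Auxiliary parameters}

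From now on $S$ and $\sigma$ are as in Theorem \ref{thm:2}. Write $L(\Psi)=L(\frac12,\Psi\times\sigma)$. This number is the product of the finite numbers $L(\Pi_i)$ over the summands of $\Psi$.

\begin{lem}\label{lem:nv}
If $\Psi$ has odd dimension at least $n-1$, then $\sigma$ matches $\Psi$, and $p(\Psi,\sigma)\ne0$ if and only if $L(\Psi)\ne0$.
\end{lem}

\begin{proof}
At a non-split $v\in S$, the parameter of $\sigma_v$ has no conjugate-symplectic irreducible summand. So it has the form $\rho\oplus\rho^*$, and all the root numbers in (B) equal $1$. They also equal $1$ outside $S$. Hence at every place the distinguished pair is $(\pi(\Psi)_v,\sigma_v)$. By (A), (B) and (C), the period is non-zero on $\pi(\Psi)\otimes\sigma$ exactly when $L(\Psi)\ne0$. By (D), it is then non-zero on spherical vectors.
\end{proof}

\begin{lem}\label{lem:aux}
There are infinitely many cuspidal parameters $A$ of dimension $n-1$ with $L(A)\ne0$.
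\end{lem}

\begin{proof}
We adapt Prasad's argument \cite{Pr} so as to control ramification. Let $v\in S$ be finite and split. The restriction of the generic representation $\sigma_v$ to $\GL_{n-1}(F_v)$ contains the Gelfand--Graev representation \cite{BZ}. So it has non-zero vectors in any given supercuspidal Bernstein component. Take a spherical $\xi\in\sigma$ with such a component at $v$.

By strong approximation for $SU(W)$, the set $G_{n-1}(\A)U(W)(F_\infty)$ has dense image in $[U(W)]$. Hence some archimedean translate of $\xi$ has non-zero restriction to $[G_{n-1}]$. This restriction is cuspidal, by the choice at $v$. It pairs non-trivially with a cuspidal representation which is unramified outside $S$ and supercuspidal at $v$. The parameter $A$ of that representation is cuspidal, and $L(A)\ne0$ by (C). Different Bernstein components give different $A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}\label{par:proof2}

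Say that two cuspidal parameters have the same \emph{type} if they have the same components at $S$. Each type is finite. Let $\Pi,\Pi'$ have the same type, with $L(\Pi)L(\Pi')\ne0$. Their dimension may now be odd or even. Call a parameter $\Psi$ a \emph{complement} if it is disjoint from $\Pi$ and $\Pi'$, if $L(\Psi)\ne0$, and if $\dim\Pi+\dim\Psi$ is odd and at least $n-1$. By Lemma \ref{lem:nv}, the quotient
\[
q(\Psi)=p(\Pi\boxplus\Psi,\sigma)\big/p(\Pi'\boxplus\Psi,\sigma)
\]
is defined and non-zero. We claim that it does not depend on the complement.

Let $\Omega$ have even dimension, be disjoint from $\Pi,\Pi',\Psi$, and satisfy $L(\Omega)\ne0$. The parameters $\Pi\boxplus\Psi$ and $\Pi'\boxplus\Psi$ have the same components at $S$. By Theorem \ref{thm:1}, adding $\Omega$ multiplies their two periods by the same number. This number is non-zero by Lemma \ref{lem:nv}. Hence
\[
q(\Psi\boxplus\Omega)=q(\Psi).
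\]
Now let $\Psi,\Psi'$ be disjoint complements. If they have even dimension, then $q(\Psi)=q(\Psi\boxplus\Psi')=q(\Psi')$. If they have odd dimension, take a new $A$ from Lemma \ref{lem:aux}; then $q(\Psi)=q(\Psi\boxplus\Psi'\boxplus A)=q(\Psi')$. For two arbitrary complements, Lemma \ref{lem:aux} supplies a third which is disjoint from both. This proves the claim.

For each type choose a sum $\Psi_0$ of one or two parameters from Lemma \ref{lem:aux}, disjoint from all members of the type and of the opposite parity. Define
\[
s(\Pi,\sigma)=p(\Pi\boxplus\Psi_0,\sigma).
\]
By Lemma \ref{lem:nv} this vanishes exactly when $L(\Pi)$ does.

If some $L(\Pi_i)$ is zero, both sides of the formula in the theorem vanish. Otherwise consider the non-zero quotient
\[
p(\Pi_1\boxplus\dots\boxplus\Pi_k,\sigma)\Big/\prod_is(\Pi_i,\sigma).
\]
By the claim, it is unchanged when one $\Pi_i$ is replaced by a new parameter of the same type with non-zero $L$-value. Any two collections with the same types and with non-zero $L$-values are joined by such replacements. So the quotient depends only on $\sigma$ and on the types. \qed

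\appendix
\section{A lemma}

Let $v\notin S$ be split. Over $F_v$ the unitary groups become general linear groups, and
\[
\bV(V,V\perp V')=(V\otimes J)\oplus V'.
\]
Here $J$ has a basis $\epsilon_1,\dots,\epsilon_{d-1}$, with $\epsilon_i$ of weight $i-r-1$, $x\epsilon_i=\epsilon_{i-1}$ and $x\epsilon_1=0$. The space $V'$ has weight $0$ and is killed by $x$. Put $\delta=b-\dim V$. It equals $1$ for $\theta$ and $0$ for $T$. Let $\mathcal J$ be the module of $(U_{>0},\psi_x)$-coinvariants of $X_{b,v}$, with the action of $\GL(V)$ twisted by $\omega_v^{-1}=(\chi_1\cdots\chi_d)^{-1}$.

\begin{lem}\label{lem:app}
The $\GL(V)\times\GL(V')$-module $\mathcal J$ has a finite filtration whose quotients are normalized parabolic inductions of representations
\[
C_c^\infty(\GL_{c_0})\otimes\bigotimes_{s=1}^d
\Big(\chi_s^{-1}|\cdot|^{-\eta_sa_s/2}\circ{\det}_{c_s}\ \boxtimes\ \chi_s|\cdot|^{\eta_sc_s/2}\circ{\det}_{a_s}\Big).
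\]
Here $a_s=c_s+\delta$, and $\eta_s=1$ for $s\le r+1$, $\eta_s=-1$ for $s>r+1$.

Consequently, on each quotient the two spherical Hecke algebras act compatibly with the following map of Satake parameters: pass to the contragredient on $\GL(V)$ and, if $\delta=1$, adjoin $\chi_1,\dots,\chi_d$.
\end{lem}

\begin{proof}
The last assertion follows from the first. Indeed, compare the segment of length $a_s$ centred at $\eta_sc_s/2$ with the segment of length $c_s$ centred at $\eta_sa_s/2$. They are equal if $\delta=0$. If $\delta=1$, the former is the latter with the exponent $0$ adjoined.

\emph{The orbits.} The representation $X_{b,v}$ is a space of sections over the variety of flags $0=L_0\subset\dots\subset L_d=\bV$ with quotients of dimension $b$. Each $U_{>0}$-orbit contains exactly one graded flag. The character $\psi_x$ is trivial on its stabilizer if and only if $xL_s\subset L_{s-1}$ for all $s$. By \cite{BZ}, $\mathcal J$ is the space of sections of a line bundle over the set of graded flags with this property.

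Fix such a flag. Then $V\otimes\epsilon_i\subset L_{i+1}$ and $x^{i-1}L_{i-1}=0$. So in a weight $i-r-1\ne0$, the flag is given by a single subspace $S_i\subset V$, the trace of $L_i$. In weight $0$, the traces of $L_1,\dots,L_r$ lie in $V'$, and those of $L_{r+2},\dots,L_d$ contain $V$. Let $L\subset V\oplus V'$ be the trace of $L_{r+1}$. The remaining conditions are
\[
S_{d-1}\subset\dots\subset S_{r+2}\subset L\cap V\subset\mathrm{pr}_VL\subset S_r\subset\dots\subset S_1\subset V .
\]
Call the successive quotients of this flag $A_d,\dots,A_{r+2},A_0,A_{r+1},\dots,A_1$. Similarly $V'$ carries a flag with quotients $A'_1,\dots,A'_{r+1},A_0',A'_{r+2},\dots,A'_d$. The subspace $L$ is determined by an isomorphism $A_0\simeq A_0'$.

Put $c_s=\dim A_s$ and $a_s=\dim A_s'$. The condition $\dim L_s/L_{s-1}=b$ says that $a_s=c_s+\delta$ for $s\ge1$. So $\GL(V)\times\GL(V')$ has finitely many orbits, indexed by the $c_s$. They give the filtration. It remains to compute the inducing characters.

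\emph{The characters.} Say that a vector of $L_s/L_{s-1}$ has level $s$. A line $\alpha'\subset A'_s$ has level $s$. For a line $\alpha\subset A_s$, the line $\alpha\otimes\epsilon_i$ has level $i$ if $i<s$, and level $i+1$ otherwise. Thus $\alpha$ occurs once in each level other than $s$. A line of $A_0$, together with its copy in $A_0'$, occurs once in every level. After the twist by $\omega_v^{-1}$, this accounts for the characters $\chi_s^{\pm1}$.

Let $\mathsf T=\bigoplus_{s<s'}\operatorname{Hom}(L_s/L_{s-1},L_{s'}/L_{s'-1})$ be the tangent space of the flag variety, with its grading. Let $\mathsf O$ be the tangent space of the $\GL(V)\times\GL(V')$-orbit. The inducing half-density is $|\det\mathsf T|^{-1/2}$. Integration over $U_{>0}$ contributes $|\det\mathsf T_{>0}|$. Normalizing the induction contributes $|\det\mathsf O|^{1/2}$. So we need $|\det|^{1/2}$ of the virtual representation
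\[
\mathsf T_{>0}-\mathsf T_{\le0}+\mathsf O .
\]
We compute its determinant one pair of lines at a time. Each pair contributes a power of the ratio of its two characters.
\begin{itemize}
\item For two lines of $V'$, the contributions of $\mathsf T_0$ and $\mathsf O$ cancel.
\item Let $\alpha\subset A_s$ and $\beta\subset A_{s'}$ with $s<s'$. The pairs $(\alpha\otimes\epsilon_i,\beta\otimes\epsilon_{i'})$ with $i\ne i'$ contribute $s'-s-1$ to the exponent of $\alpha$. Those with $i=i'$ contribute $-(s'-s)$, and $\mathsf O$ contributes $1$. The total is $0$.
\item Let $\alpha\subset A_s$ and $\alpha'\subset A'_{s'}$. The line $\alpha\otimes\epsilon_i$ contributes nothing if its level is $s'$. Otherwise it contributes to the exponent of $\alpha$ the sign of its weight, if that weight is non-zero. In weight zero it contributes the sign of $s'$ minus its level. The total is $0$ if $s'\ne s$, and $-\eta_s$ if $s'=s$.
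\end{itemize}
As a representation of the torus, $A_0\oplus A_0'$ may be counted either with $A_{r+1}\oplus A'_{r+1}$ or with $A_{r+2}\oplus A'_{r+2}$. When pairing it with $A_s$ or $A_s'$, choose an index different from $s$. This is consistent with the order in the two flags, and it shows that the contribution is zero.

Hence a line of $A_s$ has exponent $-\eta_sa_s$, a line of $A_s'$ has exponent $\eta_sc_s$, and a line of $A_0$ has exponent $0$. Taking square roots gives the lemma.
\end{proof}

\end{document}
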